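\documentclass[a4paper,11pt]{article}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Bel}{\mathcal{B}}
\newcommand{\Amp}{\mathcal{L}}
\newcommand{\Hol}{\mathcal{O}}
\newcommand{\Cau}{\mathcal{C}}
\newcommand{\Sch}{\mathcal{S}}
\newcommand{\Dom}{\mathcal{D}}
\newcommand{\cc}{\mathbf{c}}
\newcommand{\tcc}{\tilde{\mathbf{c}}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
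\newcommand{\dbar}{\bar\partial}
\newcommand{\ddt}{\frac{\dd}{\dd t}\Big|_{t=0}}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\supp}{supp}

\title{From the Sewing Axiom to the Virasoro Algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Geometric treatments of 2D conformal field theory postulate, besides conformal invariance and sewing, that amplitudes are differentiable in the complex structure and Weyl covariant. We derive these properties from sewing.

Our main theorem is an analogue of the solution of Hilbert's fifth problem. If a Segal conformal field theory on separable Banach spaces has Borel measurable annulus amplitudes, then it is smooth in every genus, it has a holomorphic stress tensor with the Schwarzian transformation law, and it carries two commuting representations of the Virasoro algebra. We assume no unitarity, positivity or holomorphicity, and no condition on the spectrum.

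The anomaly of the theory may be a modular functor of any finite rank. We show that it is always projectively flat. When the two central charges agree, it is a topological modular functor tensored with a power of the real determinant line.

\medskip
\noindent\textbf{Keywords:} conformal anomaly, conformal field theory, Hilbert's fifth problem, modular functor, Virasoro algebra

\noindent\textbf{MSC:} Primary: 81T40, 17B68; Secondary: 30C62, 32G15, 81T50
\end{abstract}

\tableofcontents

\section{Introduction}

Why does a conformally invariant model in two dimensions have a stress tensor and a central charge? Since Belavin, Polyakov~\&~Zamolodchikov~\cite{BPZ84}, the predictions of conformal field theory (CFT) have rested on these objects and on the Virasoro algebra that they generate. The geometric axioms of Segal~\cite{Seg04} ask for something more primitive: an operator for each Riemann surface, such that sewing of surfaces corresponds to composition of operators. The usual passage from the second picture to the first adds two postulates, namely smooth dependence on the surface and Weyl covariance with the Liouville action~\cite{FS87,Gaw99}.

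Maibach~\&~Peltola~\cite{MP24} start from Weyl covariance, encode it in the real determinant line, and compute the Virasoro cocycle from it. They ask whether this is the only anomaly that conformal symmetry can produce. The smoothness postulate raises a similar question. It matters most in random geometry, where models are usually not unitary and arise as limits that give no control on derivatives. For example, differentiability is a hypothesis in Doyon's construction of the stress tensor of conformal loop ensembles~\cite{Doy13}.

The purpose of this article is to show that both postulates are theorems. The situation resembles Hilbert's fifth problem, where a group law forces a continuous structure to be smooth~\cite{Gle52}. Here the sewing axiom plays the role of the group law.

\subsection{Sewing, amplitudes, and the conformal anomaly}

Fix a set of labels with a distinguished \emph{vacuum} label $0$. A \emph{surface} is a compact connected Riemann surface with any number of incoming boundary circles and at most one outgoing boundary circle. Each circle has a label and a parametrization by $\{|z|=1\}$. For some $\delta>0$, the parametrization extends to a holomorphic embedding of $\{1\le|z|<1+\delta\}$ if the circle is incoming, and of $\{1-\delta<|z|\le1\}$ if it is outgoing. Isomorphisms preserve all these data.

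We write $\Sigma\circ\Sigma'$ for the result of sewing the outgoing circle of $\Sigma'$ to a specified incoming circle of $\Sigma$ with the same label. A \emph{disk} has genus zero and a single boundary circle, which is outgoing with label $0$. The closed unit disk is $\D$. An \emph{annulus} has genus zero, one incoming circle, and one outgoing circle with the same label.

\begin{definition}\label{def:theory}
A \emph{modular functor} $E$ consists of finite-dimensional complex vector spaces $E(\Sigma)$, functorial under isomorphisms, and natural sewing maps
\[
E(\Sigma)\otimes E(\Sigma')\longrightarrow E(\Sigma\circ\Sigma'),\qquad x\otimes y\longmapsto x\circ y ,
\]
such that iterated sewing does not depend on the order. We require that $E$ is one-dimensional on disks and annuli, and that the sewing map is bijective if one of the two surfaces is a disk or an annulus.

A \emph{Segal theory} with anomaly $E$ consists of a complex Banach space $H_\lambda$ for each label and linear maps $Z\colon E(\Sigma)\to\Amp(\Sigma)$. Here $\Amp(\Sigma)$ is the Banach space of bounded multilinear maps from the spaces of the incoming circles to the space of the outgoing circle, or to $\C$ if there is none. We require that the \emph{amplitudes} $Z(x)$ are invariant under isomorphisms, that $Z(x\circ y)=Z(x)\circ Z(y)$, and that $Z\ne0$ on each disk and annulus.
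\end{definition}

This is a part of Segal's definition of a weakly conformal field theory~\cite[Section~5]{Seg04}. We need neither traces nor several outgoing circles, and we put no topology on $E$. A CFT with a projective anomaly is the case of a single label, one-dimensional spaces $E(\Sigma)$, and bijective sewing maps. We then call the anomaly \emph{invertible}.

For a compact subset $K$ of the interior of $\Sigma$, let $\Bel(\Sigma,K)$ be the set of smooth Beltrami differentials $\mu$ supported in $K$ with $\|\mu\|\coloneqq\sup|\mu|<1$. With the $C^\infty$ topology, it is a convex open subset of a Fr\'echet space. Let $\Sigma^\mu$ be the surface whose holomorphic functions solve $\dbar f=\mu\,\partial f$, with unchanged boundary data.

\begin{definition}\label{def:regular}
A Segal theory is \emph{measurable} if the spaces $H_\lambda$ are separable and, for each annulus $A$ and each $K$, one can choose nonzero $x(\mu)\in E(A^\mu)$ such that all matrix coefficients $\ell(Z(x(\mu))h)$, with $h\in H_\lambda$ and $\ell\in H_\lambda^*$, are Borel functions of $\mu\in\Bel(A,K)$.

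It is \emph{continuous} if, for each annulus $A$ and each sequence $\mu_n\to0$ in $\Bel(A,K)$, some amplitudes of $A^{\mu_n}$ converge strongly to a nonzero amplitude of $A$.
\end{definition}

A \emph{family} is a smooth map $t\mapsto\mu_t$ from an open subset of a Fr\'echet space to some $\Bel(\Sigma,K)$. A \emph{smooth structure} on $E$ makes the spaces $E(\Sigma^{\mu_t})$ into a smooth vector bundle for each family, so that changes of parameter, smooth families of isomorphisms, and sewing induce smooth bundle maps. We call $E$ \emph{topological} if these bundles have flat connections for which all these maps are parallel.

Finally, we recall the real determinant line~\cite{KS07,MP24}. A conformal metric $g$ is \emph{admissible} if it equals $|\dd z/z|^2$ near each boundary circle, in the coordinate given by the parametrization. For admissible $g$ and $e^{2\sigma}g$, the \emph{conformal anomaly} is
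\[
S_L(\sigma,g)\coloneqq\frac1{12\pi}\int_\Sigma\Big(\frac12|\nabla_g\sigma|_g^2+R_g\,\sigma\Big)\mathrm{vol}_g ,
\]
where $R_g$ is the Gaussian curvature. For $a\in\C$, let $\Det^a(\Sigma)$ be the complex line spanned by symbols $[g]$, for admissible $g$, subject to
\[
[e^{2\sigma}g]=e^{-aS_L(\sigma,g)}[g].
\]
The cocycle property of $S_L$~\cite[Appendix~A]{MP24} makes this consistent. With the sewing maps $[g]\circ[g']=[g\cup g']$, we obtain a modular functor, and smooth families of metrics define its smooth structure. For real $a$ it is the complexified real determinant line.

\subsection{Main results: Virasoro symmetry and universality}

For a label $\lambda$, let $\Dom_\lambda\subseteq H_\lambda$ be the increasing union of the ranges of the amplitudes of the annuli $\{r\le|z|\le1\}$, as $r\uparrow1$. It contains the range of every amplitude with outgoing label $\lambda$. We write $\Sch f=(f''/f')'-\frac12(f''/f')^2$ for the Schwarzian derivative.

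\begin{theorem}\label{thm:main}
Every measurable or continuous Segal theory has central charges $\cc,\tcc\in\C$ for which the following hold.
\begin{enumerate}
\item\label{it:smooth} \textnormal{(Smoothness).} There is a unique smooth structure on $E$ for which the amplitudes of all surfaces are smooth in operator norm.
\item\label{it:stress} \textnormal{(Stress tensor).} For $x\in E(\Sigma)$ and a local coordinate $z$ in the interior of $\Sigma$, there are $\Amp(\Sigma)$-valued functions $T_x(z)$ and $\tilde T_x(z)$, respectively holomorphic and antiholomorphic, and compatible with sewing. For $\nu$ supported in a coordinate disk, there is a smooth section $x_t\in E(\Sigma^{t\nu})$ through $x$ such that
\[
\ddt Z(x_t)=-\frac1\pi\int\big(\nu\,T_x+\bar\nu\,\tilde T_x\big)\,\dd^2z .
\]
Under a change of coordinate $w=f(z)$, we have
\begin{equation}\label{eq:law}
T^{(z)}_x(z)=f'(z)^2\,T_x^{(w)}(f(z))+\frac{\cc}{12}\,\Sch f(z)\,Z(x),
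\end{equation}
and likewise for $\tilde T_x$, with $\overline{f'}$, $\overline{\Sch f}$, and $\tcc$.
\item\label{it:vir} \textnormal{(Virasoro symmetry).} The Laurent coefficients of $T$ and $\tilde T$ define operators $L_n,\tilde L_n$ on each $\Dom_\lambda$ such that
\[
[L_m,L_n]=(m-n)L_{m+n}+\frac{\cc}{12}(m^3-m)\delta_{m+n,0},\qquad[L_m,\tilde L_n]=0,
\]
and the $\tilde L_n$ satisfy the first relation with $\tcc$ in place of $\cc$.
\end{enumerate}
\end{theorem}

The operators $L_n$ and $\tilde L_n$ generate the complex deformations of the boundary circle; see Equation~\eqref{eq:ward}. Our second theorem identifies the anomaly.

\begin{theorem}\label{thm:anomaly}
Let $E$ be the anomaly of a measurable or continuous Segal theory. The projective bundles of $E$ have canonical flat connections, compatible with isomorphisms and sewing. Moreover, $E\otimes\Det^a$ is topological if and only if $a=\cc=\tcc$.
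\end{theorem}

For an invertible anomaly, we recover exactly the Weyl covariance postulated in~\cite{Gaw99,MP24}.

\begin{corollary}\label{cor:weyl}
If in addition the anomaly is invertible and $\cc=\tcc$, then $E\cong\Det^{-\cc}$. Thus the amplitudes can be normalized to operators $Z_g(\Sigma)$, indexed by admissible metrics and smooth in families, which are invariant under isometries and satisfy
\[
Z_{g\cup g'}(\Sigma\circ\Sigma')=Z_g(\Sigma)\circ Z_{g'}(\Sigma'),\qquad Z_{e^{2\sigma}g}(\Sigma)=e^{\cc\,S_L(\sigma,g)}Z_g(\Sigma).
\]
\end{corollary}

\begin{remark}
The construction in Section~\ref{sec:cocycle} shows that reversing orientations exchanges $\cc$ and $\tcc$. Hence $\cc=\tcc$ for every theory isomorphic to its mirror image. If such a theory is defined over $\R$, then $\cc$ is real.
\end{remark}

\begin{remark}
Some regularity hypothesis is necessary. Take $E=\C$, let $H_0$ be the $\ell^1$ space on the isomorphism classes of surfaces whose boundary is one outgoing circle, and let surfaces act by sewing. Closed surfaces are assigned the value $1$. This is a Segal theory in which non-isomorphic disks give different basis vectors.
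\end{remark}

The proof rests on two observations. First, a small deformation of a disk can be moved to any surrounding ring without changing the isomorphism class. Second, the amplitude of a pair of pants is a bounded bilinear map, so deformations with disjoint supports interact only to second order. Placing $N$ copies of a deformation on disjoint rings therefore multiplies its effect by almost $N$. This forces H\"older continuity and then differentiability (Section~\ref{sec:disk}). The derivative is again an amplitude, so the argument can be iterated.

\subsection{Remarks on earlier work}

Segal~\cite[Section~5]{Seg04} constructs a flat projective connection for \emph{holomorphic} modular functors and classifies those of rank one. Huang~\cite{Hua97} gives a detailed account in genus zero, and obtains Virasoro symmetry from amplitudes which are assumed to be meromorphic. In the real case, Maibach~\&~Peltola~\cite[Theorem~1.1]{MP26} recently proved that $\R_+$-extensions of the sewing operation are determined by their central charge, assuming smoothness and a locality condition. Theorem~\ref{thm:anomaly} needs neither assumption and holds in any finite rank. It does not contain their theorem, because we require the anomaly to be realized by amplitudes.

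For unitary positive energy representations of the Virasoro group, automatic smoothness was proved by Zellner~\cite{Zel17}. For Liouville CFT, differentiability of the annulus amplitudes was proved by probabilistic methods in~\cite{BGKR24}. That theory is not covered here, as its vacuum does not lie in its Hilbert space. We also do not claim the real analyticity postulated in~\cite{FS87}.

Several of our tools are classical. Bounding a small element through its powers is the idea behind Gleason's work~\cite{Gle52}, and we linearize an almost additive map as in~\cite{Hye41,Gaj91}. Moving deformations into collars is a form of Virasoro uniformization~\cite{Kon87,BS88}. Once smoothness is known, the steps leading to the Schwarzian and to the commutation relations follow familiar lines~\cite{BPZ84,Gaw99,Seg04,Doy13}. We give them in full because our hypotheses are different.

\section{Preliminaries}

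Measurable theories are continuous by Proposition~\ref{prop:measurable}. From now on, we fix a continuous Segal theory.

\subsection{Families of surfaces}

A map between open subsets of Fr\'echet spaces is smooth if and only if it takes smooth curves to smooth curves. Such a map is continuous, and its differential at a point is continuous and real linear~\cite[Sections~3--4]{KM97}. Any member of a family can serve as its base surface, so local statements need only be proved near $\mu=0$.

For a diffeomorphism $\phi$ of $\Sigma$ supported in the interior, define $\phi^*\mu$ so that $\phi\colon\Sigma^{\phi^*\mu}\to\Sigma^\mu$ is an isomorphism. If $\phi_t$ is the flow of a vector field $v$, then $\phi_t^*0=t\,\dbar v+O(t^2)$. A small deformation can be pushed off any proper compact subset.

\begin{lemma}\label{lem:clear}
Let $K$ and $K'\neq\Sigma$ be compact subsets of the interior of $\Sigma$. For $\mu$ near $0$ in $\Bel(\Sigma,K)$, there are diffeomorphisms $\phi_\mu$, smooth in $\mu$ and supported in a fixed compact subset of the interior, such that $\phi_0=\mathrm{id}$ and $\phi_\mu^*\mu=0$ on a fixed neighborhood of $K'$.
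\end{lemma}

\begin{proof}
Choose an open neighborhood $U\ne\Sigma$ of $K'$ in the interior, with finitely many components. These are noncompact, so $U$ has a holomorphic function $F$ without critical points~\cite{GN67}. Choose $\chi,\chi'\in C_c^\infty(U,[0,1])$ with $\chi=1$ near $K'$ and $\chi'=1$ near $\supp\chi$. The Cauchy kernel of $U$~\cite{BSt49} gives a right inverse $P$ of $\dbar$, bounded from $C^{1/2}$ forms supported in $\supp\chi'$ to $C^{1,1/2}$ functions on compact subsets of $U$. For small $\mu$, solve
\[
\omega=\chi'\mu\,(\partial F+\partial P\omega)
\]
by a Neumann series. Then $F_\mu\coloneqq F+P\omega$ satisfies $\dbar F_\mu=\chi'\mu\,\partial F_\mu$ and depends smoothly on $\mu$ in $C^{1,1/2}$. Elliptic regularity, applied to this equation and its derivatives in the parameter, gives smooth dependence in $C^\infty$.

Since $F$ is an immersion, there is a unique map $\psi_\mu$ close to the identity with $F\circ\psi_\mu=F+\chi(F_\mu-F)$. It is a diffeomorphism supported in $\supp\chi$, and it is holomorphic from $\Sigma^\mu$ to $\Sigma$ near $K'$. Take $\phi_\mu=\psi_\mu^{-1}$.
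\end{proof}

Every surface is obtained from a \emph{core} $\Sigma^\circ$ by sewing a collar annulus to each boundary circle or, if the surface is closed, by sewing in one disk. Lemma~\ref{lem:clear} with $K'=\Sigma^\circ$ gives the \emph{core decomposition}: near $\mu=0$, the family $\Sigma^\mu$ is isomorphic to the fixed core sewn to families of annuli or disks.

A \emph{parametrized disk} in $\Sigma$ is a holomorphic embedding $\iota$ of a neighborhood of $\D$ into the interior of $\Sigma$. Removing the interior of $\iota(\D)$ gives a surface $\Sigma_\iota$ with a new incoming vacuum circle, and $\Sigma=\Sigma_\iota\circ\D$. We call $\iota(\{|z|<1/4\})$ the \emph{patch} of $\iota$.

\subsection{Disks and the Beltrami equation}

For smooth $\nu$ supported in the interior of $\D$, let
\[
\Cau\nu(z)\coloneqq\frac1\pi\int\frac{\nu(w)}{z-w}\,\dd^2w,\qquad\text{so that}\quad\dbar\Cau\nu=\nu\quad\text{and}\quad|\Cau\nu|\le2\|\nu\|.
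\]
Let $z+u_\nu(z)$ be the principal solution of the Beltrami equation, that is, the unique diffeomorphism of $\C$ with coefficient $\nu$ and $u_\nu(\infty)=0$. Its Neumann series~\cite[Chapter~5]{AIM09} gives, for $\|\nu\|$ below an absolute constant,
\begin{equation}\label{eq:principal}
\sup|u_\nu-\Cau\nu|\le C\|\nu\|^2,\qquad\sup|u_\nu|\le3\|\nu\|.
\end{equation}

For $0<r<1$, let $\Hol_r$ be the space of bounded holomorphic functions on $\{|z|>r\}$ vanishing at infinity, with the supremum norm $\|\cdot\|_r$. For small $u\in\Hol_r$, let $D[u]$ be the disk bounded by the parametrized curve $z+u(z)$, $|z|=1$. Thus $\D^\nu\cong D[u_\nu]$.

Conversely, let $\chi$ be a smooth radial function, equal to $0$ near $\{|z|\le r\}$ and to $1$ near $\{|z|\ge1\}$. We call the support of $\dd\chi$ its \emph{ring}. For small $u\in\Hol_r$, the map $z+\chi u$ is the principal solution for
\begin{equation}\label{eq:ring}
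R_\chi u\coloneqq\frac{u\,\dbar\chi}{1+\partial(\chi u)},\qquad\text{and hence}\qquad\D^{R_\chi u}\cong D[u].
\end{equation}
The coefficient $R_\chi u$ is supported in the ring. Near $u=0$, the map $R_\chi$ is continuous into $C^\infty$ and Lipschitz for the supremum norm.

\subsection{Normalized amplitudes}

A surface is \emph{simple} if it is obtained from a disk or an annulus by removing finitely many disjoint parametrized disks. Sewing the disks back shows that $E(\Sigma)$ is then one-dimensional and that $Z\neq0$ on it. Deformations of simple surfaces are simple.

A \emph{gauge} for a simple surface is a matrix coefficient $\theta(Y)=\ell(Y(h_1,\dots,h_n))$ on $\Amp(\Sigma)$ which does not vanish on the line $Z(E(\Sigma))$. Let $Z_\theta(\mu)$ be the amplitude of $\Sigma^\mu$ with $\theta(Z_\theta(\mu))=1$, if there is one.

\begin{lemma}\label{lem:bounded}
The map $Z_\theta$ is defined and bounded in norm near $0$ in $\Bel(\Sigma,K)$, and it is strongly continuous at $0$.
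\end{lemma}

\begin{proof}
Since $\Bel(\Sigma,K)$ is metrizable, it suffices to consider a sequence $\mu_n\to0$. Apply Definition~\ref{def:regular} and the uniform boundedness principle to the annuli in the core decomposition. We obtain a bounded sequence of amplitudes $Y_n$ of $\Sigma^{\mu_n}$ converging strongly to a nonzero amplitude $Y$ of $\Sigma$. Then $\theta(Y_n)\to\theta(Y)\ne0$, and $Z_\theta(\mu_n)=Y_n/\theta(Y_n)$ for large $n$.
\end{proof}

Fix a nonzero amplitude $\Omega\in H_0$ of $\D$ and a functional $\ell_0\in H_0^*$ with $\ell_0(\Omega)=1$. Write the amplitude of $D[u]$ normalized by $\ell_0$ as $\Omega+X(u)$, and set
\[
m(t)\coloneqq\sup\big\{\|X(u)\|\;\big|\;u\in\Hol_{1/2},\ \|u\|_{1/2}\le t\big\}.
\]
By~\eqref{eq:ring} and Lemma~\ref{lem:bounded}, $X$ is defined near $0$ in every $\Hol_r$, and $m(t)\to0$ as $t\to0$.

\section{Smoothness of the amplitudes}

\subsection{Local deformations}

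Let $\Sigma$ be simple with gauge $\theta$, let $\iota$ be a parametrized disk in $\Sigma$, and take $\phi_\mu$ from Lemma~\ref{lem:clear} with $K'=\iota(\D)$. Let $\mu$ and $\nu$ be small, with $\nu$ supported in the patch of $\iota$. Outside $\iota(\D)$, we have $\phi_\mu^*(\mu+\nu)=\phi_\mu^*\mu$. Inside, in the coordinate $\iota$ and with $\psi=\phi_\mu^{-1}$, the differential $\phi_\mu^*(\mu+\nu)$ is the coefficient $\nu^\circ$ given by
\begin{equation}\label{eq:nucirc}
\nu^\circ\circ\psi=\frac{\partial\psi}{\overline{\partial\psi}}\;\frac{\nu}{1-\bar\mu(\mu+\nu)}.
\end{equation}
It is supported in $\{|z|\le1/2\}$, and $\|\nu^\circ\|\le2\|\nu\|$. Let $M_\mu\colon H_0\to\Amp(\Sigma)$ be the amplitude of the simple surface $(\Sigma_\iota)^{\phi_\mu^*\mu}$, normalized by $\theta(M_\mu\Omega)=1$. By Lemma~\ref{lem:bounded}, it is bounded uniformly for small $\mu$. The sewing axiom and~\eqref{eq:principal} give
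\begin{equation}\label{eq:local}
Z_\theta(\mu+\nu)=\frac{M_\mu(\Omega+\xi)}{\theta(M_\mu(\Omega+\xi))},\qquad\xi=X(u_{\nu^\circ}),\qquad\|\xi\|\le m(6\|\nu\|).
\end{equation}

\begin{lemma}\label{lem:differences}
Let $\Sigma$ be simple with gauge $\theta$, and let $K_1,K_2\subseteq K$ be disjoint compact sets. There are a neighborhood of $0$ in $\Bel(\Sigma,K)$ and a constant $C$ such that, for $\mu,\nu,\nu_1,\nu_2$ in this neighborhood with $\supp\nu_i\subseteq K_i$,
\begin{gather}
\|Z_\theta(\mu+\nu)-Z_\theta(\mu)\|\le C\,m(6\|\nu\|),\label{eq:first}\\
\begin{multlined}
\|Z_\theta(\mu+\nu_1+\nu_2)-Z_\theta(\mu+\nu_1)-Z_\theta(\mu+\nu_2)+Z_\theta(\mu)\|\\
\le C\,m(6\|\nu_1\|)\,m(6\|\nu_2\|).
\end{multlined}\label{eq:second}
\end{gather}
\end{lemma}

\begin{proof}
If $\nu$ is supported in a patch, then~\eqref{eq:first} follows from~\eqref{eq:local}. In general, split $\nu$ by a finite partition of unity on $K$ subordinate to patches, and add the pieces one at a time.

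Next, suppose that $\nu_1$ and $\nu_2$ are supported in the patches of two disjoint parametrized disks. Apply Lemma~\ref{lem:clear} to the union of the disks. As in~\eqref{eq:local}, we obtain uniformly bounded bilinear maps $M_\mu$, with $\theta(M_\mu(\Omega,\Omega))=1$, such that
\[
Z_\theta(\mu+\nu_1+\nu_2)=\frac{M_\mu(\Omega+\xi_1,\Omega+\xi_2)}{\theta(M_\mu(\Omega+\xi_1,\Omega+\xi_2))}.
\]
Here $\xi_i$ depends only on $\mu$ and $\nu_i$, and $\|\xi_i\|\le m(6\|\nu_i\|)$. The right-hand side is a holomorphic function of $(\xi_1,\xi_2)$, uniformly bounded on a ball independent of $\mu$. By Cauchy's estimates, its mixed second difference is at most $C\|\xi_1\|\|\xi_2\|$.

In general, cover $K_1$ and $K_2$ by finitely many patches, so small that the disks used for $K_1$ are disjoint from those used for $K_2$. Split $\nu_1$ and $\nu_2$ accordingly. The second difference in~\eqref{eq:second} telescopes into a double sum of the second differences just estimated, with partial sums of the pieces added to $\mu$.
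\end{proof}

\subsection{Differentiation of the disk amplitude}\label{sec:disk}

The following proposition is the key step of the article.

\begin{proposition}\label{prop:disk}
There is a bounded real linear map $X'\colon\Hol_{1/2}\to H_0$ such that
\[
X(u)=X'(u)+O\big(\|u\|_{1/2}^{3/2}\big)\qquad\text{as }u\to0.
\]
\end{proposition}

\begin{proof}
Apply~\eqref{eq:first} to $\D$ and the coefficients~\eqref{eq:ring}, with a ring in $\{3/4<|z|<1\}$. We obtain $C_1\ge1$ such that
\begin{equation}\label{eq:modulus}
\|X(u)-X(u')\|\le C_1\,m(C_1\|u-u'\|_{3/4})\qquad\text{for small }u,u'\in\Hol_{3/4}.
\end{equation}
If $\|u\|_{1/2}\le bt$, divide the segment from $0$ to $u$ into $\lceil C_1b\rceil$ equal steps and apply~\eqref{eq:modulus} to each. For every fixed $b\geq1$ and small $t$, this gives
\begin{equation}\label{eq:doubling}
m(bt)\le C_1\lceil C_1b\rceil\,m(t).
\end{equation}

\emph{Approximate additivity.} Fix $N$ and cut-off functions $\chi_1,\dots,\chi_N$ with disjoint rings in $\{1/2<|z|<3/4\}$. Given $u_1,\dots,u_N\in\Hol_{1/2}$ of norm at most $t$, put $\nu_j=R_{\chi_j}u_j$ and $\nu=\sum_j\nu_j$. By~\eqref{eq:ring}, the normalized amplitude of $\D^{\nu_j}$ is exactly $\Omega+X(u_j)$. Apply~\eqref{eq:second} with $\mu=0$ to $\nu_1+\dots+\nu_{j-1}$ and $\nu_j$, sum over $j$, and use~\eqref{eq:doubling}. For small $t$, we find
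\begin{equation}\label{eq:additive}
\Big\|X(u_\nu)-\sum_{j=1}^NX(u_j)\Big\|\le B_N\,m(t)^2,\qquad\Big\|u_\nu-\sum_{j=1}^Nu_j\Big\|_{3/4}\le B_N\,t^2,
\end{equation}
with a constant $B_N$. The second inequality follows from~\eqref{eq:principal}, the linearity of $\Cau$, and $u_{\nu_j}=\chi_ju_j$.

\emph{H\"older continuity.} Take all $u_j$ equal to $u$. For small $t$, depending on $N$, we have $\|u_\nu\|_{3/4}\le2Nt$. Taking the supremum over $u$ in~\eqref{eq:additive} and using~\eqref{eq:modulus} yields
\[
N\,m(t)\le C_1\,m(2C_1Nt)+B_N\,m(t)^2 .
\]
Since $m(t)\to0$, the last term is at most $Nm(t)/2$ for small $t$. Importantly, $C_1$ does not depend on $N$. We may thus fix $N$ so large that $2C_1/N\le b^{-3/4}$, where $b=2C_1N$. Then $m(t)\le b^{-3/4}m(bt)$ for all small $t$, and iteration gives $m(t)=O(t^{3/4})$.

\emph{Linearization.} Insert this bound into~\eqref{eq:modulus} and into~\eqref{eq:additive} with $N=2$. We obtain
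\begin{equation}\label{eq:hyers}
\|X(u+u')-X(u)-X(u')\|\le Ct^{3/2}\qquad\text{if }\|u\|_{1/2},\|u'\|_{1/2}\le t,
\end{equation}
for small $t$. Consecutive terms of the sequence $2^nX(2^{-n}u)$ therefore differ by at most $C2^{-n/2}\|u\|_{1/2}^{3/2}$. The sequence converges to a limit $X'(u)$ satisfying the asserted estimate. By~\eqref{eq:hyers}, $X'$ is additive. Since it is bounded on a ball, it is continuous and real linear.
\end{proof}

\begin{proposition}\label{prop:simple}
For a simple surface, $Z_\theta$ is smooth in operator norm wherever it is defined.
\end{proposition}

\begin{proof}
We prove by induction on $k$ that $Z_\theta(\mu_t)$ is $C^k$, simultaneously for all simple surfaces, gauges, and finite-dimensional families. By changing the base surface, we need only consider a neighborhood of a parameter where $\mu_t=0$. The case $k=0$ is~\eqref{eq:first}.

Choose a finite partition of unity $(\rho_j)$ on $K$ subordinate to patches. Let $M_{j,\mu}$ be the map in~\eqref{eq:local} for the $j$th patch. Let $\Lambda_{j,\mu}\nu$ be the linearization of $\nu^\circ$ in $\nu$, obtained by replacing the last denominator in~\eqref{eq:nucirc} by $1-|\mu|^2$. Define
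\[
G_j(\mu,\nu)\coloneqq Y-\theta(Y)\,Z_\theta(\mu),\qquad\text{where}\quad Y=M_{j,\mu}\,X'\big(\Cau\Lambda_{j,\mu}(\rho_j\nu)\big).
\]
This is real linear in $\nu$. By~\eqref{eq:local},~\eqref{eq:principal}, and Proposition~\ref{prop:disk},
\begin{equation}\label{eq:increment}
Z_\theta(\mu+\rho_j\nu)-Z_\theta(\mu)=G_j(\mu,\nu)+O(\|\nu\|^{3/2}),
\end{equation}
uniformly for small $\mu$. The argument of $X'$ is smooth in $(\mu,\nu)$, and $M_{j,\mu}$ is a normalized amplitude of a family of simple surfaces. The induction hypothesis thus shows that $G_j$ is $C^k$ along finite-dimensional smooth families of pairs $(\mu,\nu)$.

Now apply~\eqref{eq:increment} successively to the pieces $\rho_j\nu$ of an increment $\nu$ of $\mu_t$ in the $i$th coordinate. Dividing by the step and letting it tend to zero, we get
\[
\partial_{t_i}Z_\theta(\mu_t)=\sum_jG_j(\mu_t,\partial_{t_i}\mu_t).
\]
The right-hand side is $C^k$, so $Z_\theta(\mu_t)$ is $C^{k+1}$.
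\end{proof}

\subsection{Projective transport and general surfaces}

Call a section $x_t$ of $E$ over a family of simple surfaces \emph{regular} if $Z(x_t)$ is smooth and nowhere zero. By Proposition~\ref{prop:simple}, regular sections exist locally. Any two differ by a smooth nonvanishing scalar factor. They are preserved by isomorphisms and by sewing with regular sections over disks or annuli.

Fix any surface $\Sigma$, and consider germs at a parameter $t_0$ of families on $\Sigma$. We write $\doteq$ for equality of linear maps up to a smooth nonvanishing scalar function of $t$. Let $U$ be an open topological disk in the interior of $\Sigma$. Two germs $\mu,\mu'$ are \emph{adjacent in $U$} if they agree outside a compact subset of $U$. In that case, there are decompositions of families
\[
\Sigma^{\mu_t}\cong P_t\circ D_t,\qquad\Sigma^{\mu'_t}\cong P_t\circ D'_t,
\]
along a common seam in $U$ surrounding this compact set, with disks $D_t,D_t'$. The seam is provided at $t_0$ by uniformizing $U$, and at nearby parameters by Lemma~\ref{lem:clear}. Choose regular sections $y_t,y_t'$ over $D_t,D_t'$, and define isomorphisms
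\begin{equation}\label{eq:transport}
\tau(\mu',\mu)\colon E(\Sigma^{\mu_t})\longrightarrow E(\Sigma^{\mu'_t}),\qquad p\circ y_t\longmapsto p\circ y'_t .
\end{equation}

\begin{lemma}\label{lem:transport}
Up to $\doteq$, the maps~\eqref{eq:transport} are independent of all choices, and they extend uniquely to all pairs of germs so that
\begin{equation}\label{eq:triangle}
\tau(\mu'',\mu')\,\tau(\mu',\mu)\doteq\tau(\mu'',\mu).
\end{equation}
The extension commutes with sewing up to $\doteq$, and it preserves regular sections over simple surfaces. If $\phi_t$ is a smooth family of diffeomorphisms supported in a compact subset of the interior, with $\phi_{t_0}=\mathrm{id}$, then the induced maps satisfy $(\phi_t)_*\doteq\tau(\mu,\phi^*\mu)$.
\end{lemma}

\begin{proof}
Any two seams in $U$ lie inside a third one. Passing to the larger seam replaces $y_t,y_t'$ by $a_t\circ y_t,a_t\circ y_t'$, where $a_t$ is a regular section over the annuli between the seams. By associativity, this does not change~\eqref{eq:transport}. Using a single seam, we also obtain~\eqref{eq:triangle} for germs adjacent in the same $U$. If $\mu,\mu'$ are adjacent in both $U$ and $U'$, split $\mu'-\mu$ by a partition of unity into pieces supported in small disks in $U\cap U'$. This shows independence of $U$.

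A partition of unity connects any two germs by a chain of adjacent ones. We must show that transport along a closed chain $\mu^0,\mu^1,\dots,\mu^n=\mu^0$ is $\doteq\mathrm{id}$. Choose a partition of unity $\rho_1,\dots,\rho_J$ on the union of the supports, so fine that each set $\supp\rho_i\cup\supp\rho_j$ lies in an open topological disk. This is possible because two small balls either lie in a slightly larger ball or can be joined by a thin strip. For $k\in\{0,\dots,n-1\}^J$, put
\[
\mu^{[k]}\coloneqq\sum_{j=1}^J\rho_j\,\mu^{k_j}.
\]
As a pointwise convex combination, it has modulus less than $1$. Changing one entry of $k$ gives an adjacent germ. Each step $\mu^a\to\mu^{a+1}$ can be replaced by changing the entries one at a time, since all these changes occur in the disk of that step. We thus get a closed edge path in a product of $J$ simplices. Every two-dimensional face of this product involves at most two entries, so the changes along its boundary occur in one disk, and transport around it is trivial. The product is simply connected, which proves the claim.

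The assertions on sewing and regular sections need only be checked for~\eqref{eq:transport}. The first follows from associativity, and the second from the fact that $P_t$ is simple if $\Sigma$ is. Finally, near $t_0$, the family $\phi_t$ is a product of smooth families supported in disks, by the usual fragmentation with a partition of unity~\cite{PS70}. For one such factor, choose the seam outside its support. The factor then acts trivially on $P_t$ and takes a regular section over the disks to a regular section.
\end{proof}

\begin{proof}[Proof of item~\ref{it:smooth} of Theorem~\ref{thm:main}]
Near $t_0$, trivialize $E(\Sigma^{\mu_t})$ by transport from the constant family $\mu_{t_0}$. By~\eqref{eq:triangle}, the transition functions are locally constant matrices times smooth scalars. Lemma~\ref{lem:transport} shows that in these trivializations, isomorphisms of families and sewing maps have the same form. Thus $E$ has a smooth structure, and its projective bundles have compatible flat connections. This also proves the first assertion of Theorem~\ref{thm:anomaly}.

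Over disks and annuli, the nonvanishing smooth sections are the regular ones. By the core decomposition, every family locally has a smooth frame obtained by sewing regular sections to a basis of $E(\Sigma^\circ)$. The amplitudes of this frame are smooth. For uniqueness, smoothness of $Z$ determines the smooth sections over disks. Smoothness of sewing then forces the maps~\eqref{eq:transport} to be smooth.
\end{proof}

\section{Computation of the anomaly}

\subsection{The Schwarzian cocycle}\label{sec:cocycle}

Let $F$ be a modular functor with a smooth structure. A \emph{reference section} is a nonvanishing section $\varepsilon(\nu)\in F(\D^\nu)$, defined and smooth near $0$ in each $\Bel(\D,K)$, such that
\begin{equation}\label{eq:reference}
(\phi_t)_*\,\varepsilon(\phi_t^*0)=\varepsilon(0)+O(t^2)
\end{equation}
for every flow $\phi_t$ supported in the interior of $\D$. For $F=E$, the section normalized by $\ell_0$ is a reference section, since it is invariant under isomorphisms. In this section we only consider functors which have one.

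Let $\iota$ be a parametrized disk in $\Sigma$, let $\nu$ be supported in the interior of $\iota(\D)$, and let $s$ be a smooth section of $F$ near $0$ in $\Bel(\Sigma,K)$. Write
\begin{equation}\label{eq:nabla}
s(t\nu)=p(t)\circ\varepsilon(t\,\iota^*\nu),\qquad\text{and set}\qquad\nabla^\iota_\nu s\coloneqq p'(0)\circ\varepsilon(0),
\end{equation}
where $p(t)$ lies in the fixed space $F(\Sigma_\iota)$. If $v$ is a vector field supported in the interior of $\iota(\D)$, with flow $\phi_t$, then~\eqref{eq:reference} gives
\begin{equation}\label{eq:basic}
\nabla^\iota_{\dbar v}\,s=\ddt(\phi_t)_*\,s(\phi_t^*0).
\end{equation}

For a parametrized disk $f$ in $\D$, define a scalar $a_f(\nu)$ by $\nabla^f_{f_*\nu}\varepsilon=a_f(\nu)\,\varepsilon(0)$. Associativity of sewing gives
\begin{equation}\label{eq:change}
\nabla^{\iota\circ f}_\nu s=\nabla^\iota_\nu s+a_f\big((\iota\circ f)^*\nu\big)\,s(0).
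\end{equation}
The functional $a_f$ is continuous and real linear on test functions, and it vanishes on every $\dbar v$ by~\eqref{eq:reference} and~\eqref{eq:basic}. Weyl's lemma, applied to its complex linear and antilinear parts, shows that
\[
a_f(\nu)=\frac1\pi\int\big(\nu\,q_f+\bar\nu\,\tilde q_f\big)\,\dd^2z,
\]
with $q_f$ holomorphic and $\tilde q_f$ antiholomorphic in $\{|z|<1\}$.

\begin{proposition}\label{prop:schwarzian}
The reference section can be chosen so that, for all $f$,
\[
q_f=\frac{\cc}{12}\,\Sch f,\qquad\tilde q_f=\frac{\tcc}{12}\,\overline{\Sch f},
\]
with constants $\cc,\tcc\in\C$ depending only on $F$.
\end{proposition}

\begin{proof}
We treat $q_f$; the argument for $\tilde q_f$ is the same. Write $h^*q=(q\circ h)(h')^2$. Equation~\eqref{eq:change} gives the cocycle identity
\begin{equation}\label{eq:cocycle}
q_{f\circ h}=h^*q_f+q_h .
\end{equation}
Along a smooth family of embeddings, $q_f(z)$ is smooth in the parameter and in $z$. Indeed, sewing is smooth, and $q_f(z)$ is obtained by testing the linear part of $a_f$ against a radial bump function centered at $z$.

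\emph{Dilations.} Multiplying $\varepsilon(\nu)$ by $\exp(\frac1\pi\int\nu\,k\,\dd^2z)$, with $k$ holomorphic, gives another reference section and adds $f^*k-k$ to $q_f$. Let $d(z)=z/2$. The series $k=\sum_{n\ge0}(d^n)^*q_d$ converges locally uniformly, and this choice makes $q_d=0$. Every dilation $z\mapsto\lambda z$ with $0<|\lambda|<1$ commutes with $d$. Thus~\eqref{eq:cocycle} gives $q_\lambda=d^*q_\lambda$, and iteration gives $q_\lambda=0$. Consequently $q_{\lambda f}=q_f$. We use this identity to define $q_f$ for all univalent maps $f$ from a neighborhood of $\D$ to $\C$.

\emph{Translations.} For $f_b(z)=z+b$, we have $\lambda f_b(z)=f_{\lambda b}(\lambda z)$. Hence $q_{f_b}(z)=\lambda^2q_{f_{\lambda b}}(\lambda z)$, which tends to zero as $\lambda\to0$. So $q$ vanishes on affine maps. By~\eqref{eq:cocycle}, it remains to compute $Q(f)\coloneqq q_f(0)$ for $f(z)=z+b_2z^2+b_3z^3+\cdots$.

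\emph{Higher jets.} The maps $f^\lambda(z)=\lambda^{-1}f(\lambda z)$ satisfy $Q(f^\lambda)=\lambda^2Q(f)$. In particular, the smooth function $G(x,y)=Q(z+xz^2+yz^3)$ satisfies $G(\lambda x,\lambda^2y)=\lambda^2G(x,y)$ for complex $\lambda$. Comparing Taylor coefficients in $\lambda$ and $\bar\lambda$ gives $G(x,y)=\alpha y+\beta x^2$. For general $f$, we have
\[
f^\lambda(z)=z+\lambda b_2z^2+\lambda^2b_3z^3+\lambda^3r_\lambda(z),
\]
with $r_\lambda$ smooth in $\lambda$. Since $Q(z+xz^2+yz^3+wr_\lambda)$ is smooth in $(x,y,w,\lambda)$, we get $Q(f^\lambda)=G(\lambda b_2,\lambda^2b_3)+O(|\lambda|^3)$. Hence $Q(f)=\alpha b_3+\beta b_2^2$.

By~\eqref{eq:cocycle} and rescaling, $Q$ is additive under composition of such maps close to the identity. Composing $z+xz^2$ with itself gives $z+2xz^2+2x^2z^3+\cdots$, so $2\alpha+4\beta=2\beta$. Thus $Q(f)=\alpha(b_3-b_2^2)=\frac\alpha6\Sch f(0)$, and we take $\cc=2\alpha$.

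Lastly, the derivative of the ratio of any two reference sections vanishes on every $\dbar v$, so their cocycles differ by $f^*k-k$ with $k$ holomorphic. If both have $q_d=0$, then $d^*k=k$ and $k=0$. This proves uniqueness.
\end{proof}

We call $(\cc,\tcc)$ the \emph{central charges} of $F$, and from now on we use reference sections as in Proposition~\ref{prop:schwarzian}. Central charges add under tensor products. The central charges of a Segal theory are those of its anomaly.

\subsection{The real determinant line}

\begin{lemma}\label{lem:det}
The central charges of $\Det^a$ are $(-a,-a)$.
\end{lemma}

\begin{proof}
Given $K$, choose an admissible metric $g$ on $\D$ equal to $|\dd z|^2$ near $K$. Let $g_\nu$ equal $|\dd z+\nu\,\dd\bar z|^2$ near $K$ and $g$ elsewhere. By locality of $S_L$, changing $g$ multiplies $[g_\nu]$ by a constant independent of $\nu$. We may therefore define $\varepsilon(\nu)$ as $[g_\nu]$ times a constant fixing $\varepsilon(0)$.

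For a flow supported in $K$, we have $\phi_t^*g=e^{2\sigma_t}g_{\phi_t^*0}$ with $\sigma_t=O(t)$ supported in $K$. The curvature of $g_{\phi_t^*0}$ on $K$ is also $O(t)$. Thus $S_L=O(t^2)$, and~\eqref{eq:reference} holds.

Near the support of $\nu$, the metrics built from the coordinates $f(z)$ and $z$ differ by the factor $e^{2\sigma}$ with $\sigma=\log|f'|$. Hence $a_f(\nu)$ is $-a$ times the variation of $S_L(\sigma,g_{t\nu})$ at $t=0$. The volume form is constant to first order, and
\[
\ddt\frac12|\nabla\sigma|^2_{g_{t\nu}}=-4\operatorname{Re}\big(\nu(\partial\sigma)^2\big),\qquad\ddt R_{g_{t\nu}}=4\operatorname{Re}(\partial^2\nu).
\]
Integrating by parts and using $\partial^2\sigma-(\partial\sigma)^2=\frac12\Sch f$, we obtain
\[
a_f(\nu)=-\frac{a}{12\pi}\int\big(\nu\,\Sch f+\bar\nu\,\overline{\Sch f}\big)\,\dd^2z.\qedhere
\]
\end{proof}

\subsection{Flatness and the proof of Theorem~\ref{thm:anomaly}}

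By Lemma~\ref{lem:det}, the central charges of $E\otimes\Det^a$ are $(\cc-a,\tcc-a)$. The remaining assertion of Theorem~\ref{thm:anomaly} thus follows from the next result.

\begin{proposition}
The functor $F$ is topological if and only if both its central charges vanish.
\end{proposition}

\begin{proof}
If $F$ is topological, a parallel section over the convex sets $\Bel(\D,K)$ is a reference section. It has $a_f=0$, because sewing is parallel.

Conversely, suppose that $a_f=0$ for all $f$. Near a common interior point, two parametrized disks contain a common smaller one. By~\eqref{eq:change}, the formula
\[
\nabla_\nu s\coloneqq\sum_j\nabla^{\iota_j}_{\rho_j\nu}s
\]
is therefore independent of the disks $\iota_j$ and of the partition of unity $(\rho_j)$. Applying it at every surface $\Sigma^\mu$ defines a connection. It is smooth, since Lemma~\ref{lem:clear} provides smooth families of parametrized disks $\phi_\mu\circ\iota_j$. It is natural under a fixed isomorphism, and~\eqref{eq:basic} holds for all $v$ supported in the interior by linearity. Together, these two facts show that families of isomorphisms are parallel. Sewing is parallel by associativity, as each $\iota_j$ can be chosen inside one of the pieces.

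It remains to show that the curvature $\mathcal R(\nu_1,\nu_2)$ at $\Sigma$ vanishes. First, $\mathcal R(\dbar v,\nu)=0$, since the family $\phi_s^*(t\nu)$ is isomorphic to a family independent of $s$. Second, let $\nu_1,\nu_2$ be supported in disjoint parametrized disks. The family $s\nu_1+t\nu_2$ consists of a fixed surface, a disk depending only on $s$, and a disk depending only on $t$. Its connection is a tensor product of flat ones, so $\mathcal R(\nu_1,\nu_2)=0$. By bilinearity, the same holds whenever the supports are disjoint.

A fine partition of unity reduces the general case to $\nu_1,\nu_2$ supported in one patch. In its coordinate, choose $\chi$ supported in $\{|z|<1\}$ and equal to $1$ on $\{|z|\le1/2\}$. Then $\nu_1-\dbar(\chi\,\Cau\nu_1)$ and $\nu_2$ have disjoint supports. The two preceding observations give $\mathcal R(\nu_1,\nu_2)=0$.
\end{proof}

\section{The stress tensor and the Virasoro algebra}

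\subsection{Construction of the stress tensor}

\begin{proof}[Proof of item~\ref{it:stress} of Theorem~\ref{thm:main}]
The differential of $Z(\varepsilon(\nu))$ at $\nu=0$ is a real linear $H_0$-valued distribution, which vanishes on every $\dbar v$ by~\eqref{eq:reference}. By Weyl's lemma,
\[
\ddt Z(\varepsilon(t\nu))=-\frac1\pi\int\big(\nu\,\Theta+\bar\nu\,\tilde\Theta\big)\,\dd^2z,
\]
where $\Theta$ is holomorphic and $\tilde\Theta$ is antiholomorphic in $\{|z|<1\}$. (The vector-valued case follows from the scalar one, by testing with functionals and convolving with a radial bump function.)

Given $x\in E(\Sigma)$ and a parametrized disk $\iota$, write $x=p\circ\varepsilon(0)$. Define $T_x^\iota(z)$ and $\tilde T_x^\iota(z)$ by inserting $\Theta(z)$ and $\tilde\Theta(z)$ into the new circle of the amplitude $Z(p)$. For any smooth section $s$ through $x$, Equation~\eqref{eq:nabla} gives, in the coordinate $\iota$,
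\begin{equation}\label{eq:variation}
\ddt Z(s(t\nu))=Z(\nabla^\iota_\nu s)-\frac1\pi\int\big(\nu\,T^\iota_x+\bar\nu\,\tilde T^\iota_x\big)\,\dd^2z .
\end{equation}
For $x_t=p\circ\varepsilon(t\nu)$, the first term vanishes. The left-hand side of~\eqref{eq:variation} does not depend on $\iota$. Comparing $\iota$ with $\iota\circ f$ by means of~\eqref{eq:change} and Proposition~\ref{prop:schwarzian}, we obtain~\eqref{eq:law}. In particular, small round disks define $T_x$ consistently in any coordinate chart. Associativity gives the compatibility with sewing:
\begin{equation}\label{eq:Tsew}
T_{x\circ y}=T_x\circ Z(y)\ \text{ on }\Sigma,\qquad T_{x\circ y}=Z(x)\circ T_y\ \text{ on }\Sigma'.
\end{equation}
The same arguments apply to $\tilde T$.
\end{proof}

Now let $A_t\subset\C$ be a smooth family of annuli, with the incoming circle on the inside. Suppose that at $t=0$ the inner and outer boundary parametrizations move with velocities $v_-$ and $v_+$, holomorphic near the respective curves. The infinitesimal Beltrami differential is $\dbar v$, where $v$ is a smooth vector field equal to $v_\pm$ near the boundary. For a smooth section $x_t$ through $x\ne0$, Equation~\eqref{eq:variation}, a partition of unity, and Stokes' theorem give
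\begin{equation}\label{eq:ward}
\ddt Z(x_t)=\kappa\,Z(x)-J_x(v_+)+J_x(v_-)
\end{equation}
for some $\kappa\in\C$, where
\[
J_x(v)\coloneqq\frac1{2\pi\ii}\oint v\,T_x\,\dd z-\frac1{2\pi\ii}\oint\bar v\,\tilde T_x\,\dd\bar z .
\]
The contours run counterclockwise near the respective boundary curves.

\subsection{The commutation relations}

\begin{proof}[Proof of item~\ref{it:vir} of Theorem~\ref{thm:main}]
Fix a label $\lambda$. Let $\A(r,R)=\{r\le|z|\le R\}$, with parametrizations $rz$ and $Rz$. For nonzero $x\in E(\A(r,1))$ and $h\in H_\lambda$, define
\begin{align*}
L_n\,Z(x)h&\coloneqq\frac1{2\pi\ii}\oint z^{n+1}\,T_x(z)h\;\dd z,\\
\tilde L_n\,Z(x)h&\coloneqq-\frac1{2\pi\ii}\oint\bar z^{n+1}\,\tilde T_x(z)h\;\dd\bar z .
\end{align*}
As $Z(x)$ need not be injective, we first check that this is well defined. Suppose that $Z(x)h=0$. For $R>1$, every $x_R\in E(\A(r,R))$ has the form $y\circ x$. By~\eqref{eq:Tsew}, $T_{x_R}(z)h$ vanishes for $1<|z|<R$, and hence for $r<|z|<R$ by the identity theorem. Let $R\downarrow1$ along a smooth section through $x$. The amplitude with a small disk around $z$ removed is continuous in $R$, so $T_x(z)h=0$. The same holds for $\tilde T_x$.

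Equation~\eqref{eq:Tsew} also shows that the definition is independent of $r$. Taking the contour near the inner boundary, it shows that the operators preserve $\Dom_\lambda$.

Let $v(z)=b\,z^{m+1}$ with $b\in\C$, let $\phi_t$ be its flow, and put $\mathbf L=bL_m+\bar b\tilde L_m$. Let $x_t$ be the image of $x$ under the isomorphism $\phi_t\colon\A(r,1)\to\phi_t(\A(r,1))$. Then $Z(x_t)=Z(x)$, and~\eqref{eq:law} with $f=\phi_{-t}$ gives
\begin{equation}\label{eq:lie}
\ddt T_{x_t}(z)=-\Big(v\,T_x'+2v'\,T_x+\frac{\cc}{12}\,v'''\,Z(x)\Big)(z).
\end{equation}

We compute the same derivative by cutting along two fixed circles of radii $r<r_1<r_2<1$. Write $x_t=x_t^+\circ x^0\circ x_t^-$, where $x^0\in E(\A(r_1,r_2))$ is fixed and $x_t^\pm$ are smooth sections through $x^\pm$. By~\eqref{eq:ward},
\[
\ddt Z(x_t^\pm)=\kappa_\pm\,Z(x^\pm)\mp J_{x^\pm}(v).
\]
In the derivative of the constant operator $Z(x_t)$, the two terms involving $J$ cancel by~\eqref{eq:Tsew} and Cauchy's theorem. Therefore $\kappa_++\kappa_-=0$. For $r_1<|z|<r_2$, we have $T_{x_t}(z)=Z(x_t^+)\,T_{x^0}(z)\,Z(x_t^-)$, and so
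\begin{equation}\label{eq:cut}
\ddt T_{x_t}(z)=-J_{x^+}(v)\,T_{x^0}(z)\,Z(x^-)+Z(x^+)\,T_{x^0}(z)\,J_{x^-}(v).
\end{equation}

Integrate~\eqref{eq:lie} and~\eqref{eq:cut} against $z^{n+1}\dd z/2\pi\ii$. By the definition of the operators, the right-hand side of~\eqref{eq:cut} becomes $-[\mathbf L,L_n]\,Z(x)$. An integration by parts in~\eqref{eq:lie} then yields
\[
[\,bL_m+\bar b\tilde L_m,\,L_n\,]=b\,\Big((m-n)L_{m+n}+\frac{\cc}{12}(m^3-m)\,\delta_{m+n,0}\Big)\qquad\text{on }\Dom_\lambda .
\]
Since $b$ is arbitrary, this gives both the Virasoro relation and $[\tilde L_m,L_n]=0$. The same computation with $\tilde T$ gives the relation for the $\tilde L_n$.
\end{proof}

\appendix

\section{Measurable theories are continuous}

We adapt the classical Baire category argument for measurable homomorphisms.

\begin{proposition}\label{prop:measurable}
Every measurable Segal theory is continuous.
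\end{proposition}

\begin{proof}
Write $A(f,g)$ for the annulus in $\C$ between an inner parametrized curve $f$ and an outer one $g$. Every annulus is isomorphic to some $A=A(\zeta_-,\zeta_+)$. Let $\mu_n\to0$ in $\Bel(A,K)$, and let $F_n$ be the principal solutions. They converge uniformly to the identity and are holomorphic off $K$. Moreover, $A^{\mu_n}\cong A(F_n\circ\zeta_-,F_n\circ\zeta_+)$.

Choose $\gamma(z)=\zeta_-(rz)$, with $r>1$ so close to $1$ that $A(\zeta_-,\gamma)$ avoids $K$. Consider the separable Banach space of functions continuous on a thin closed ring around the unit circle and holomorphic inside it. Let $B$ be a small open ball around $\gamma$ in this space. For $g\in B$, cutting off $g\circ\gamma^{-1}-\mathrm{id}$ gives an isomorphism $A(\zeta_-,g)\cong A(\zeta_-,\gamma)^{\mu(g)}$, where $\mu(g)$ has fixed compact support and is continuous in $g$. Hence we can choose nonzero amplitudes $Y(g)$ of $A(\zeta_-,g)$ with Borel matrix coefficients.

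By separability, $\|Y(g)\|$ and the vectors $Y(g)h$ are Borel functions of $g$. A Borel map between Polish spaces has a continuous restriction to a comeager set~\cite[Theorem~8.38]{Kec95}. Applying this to the norm and to a dense sequence of vectors $h$, we find a comeager set $G\subseteq B$ on which $Y$ is strongly continuous.

For large $n$, the map $g\mapsto F_n^{-1}\circ g$ is a homeomorphism from a fixed smaller ball onto an open subset of $B$. These maps converge pointwise to the identity. By Baire's theorem, there is $g_-\in G$ in the smaller ball such that $F_n^{-1}\circ g_-\in G$ for all large $n$. The annuli
\[
A(F_n\circ\zeta_-,g_-)\cong A(\zeta_-,F_n^{-1}\circ g_-)
\]
therefore have amplitudes converging strongly to $Y(g_-)$. Choose $g_+$ near the outer boundary in the same way. Then
\[
A^{\mu_n}\cong A(g_+,F_n\circ\zeta_+)\circ A(g_-,g_+)\circ A(F_n\circ\zeta_-,g_-).
\]
The middle factor is fixed, and strongly convergent sequences of operators are bounded. The products of the amplitudes thus converge strongly to a nonzero amplitude of $A$.
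\end{proof}

\section{Triviality of invertible topological anomalies}

\begin{proof}[Proof of Corollary~\ref{cor:weyl}]
By Theorem~\ref{thm:anomaly}, $F=E\otimes\Det^{\cc}$ is topological. We show that it is trivial. Let $\phi\colon\Sigma\to\Sigma'$ be an orientation-preserving diffeomorphism which identifies the parametrized collars near the boundary. It pulls the complex structure back to some $\mu\in\Bel(\Sigma,K)$. Parallel transport from $0$ to $\mu$, followed by $\phi_*$, gives an isomorphism $F(\Sigma)\to F(\Sigma')$. These isomorphisms are functorial, invariant under isotopy, and compatible with sewing.

A diffeomorphism of $\Sigma$ to itself acts on the line $F(\Sigma)$ by a scalar. Since all sewing maps are bijective, this scalar does not change if we cap all boundary circles. Nor does it change if we then isotope the diffeomorphism to the identity on a disk and replace that disk by a surface of genus three. It is thus the value of a character of the mapping class group of a closed surface of genus at least three. This group is perfect~\cite{Pow78}, so the scalar is $1$. Hence $F(\Sigma)$ depends, canonically, only on the topological type of $\Sigma$.

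Choose nonzero elements $d$, $d'$, and $\eta$ of $F$ over a disk, a cap with one incoming circle, and a torus with one incoming and one outgoing circle, respectively. Let $\eta^k$ be the $k$-fold composite of $\eta$, and let $\eta^0$ be the element over an annulus with $\eta^0\circ d=d$. Then $\eta^0\circ\eta^0=\eta^0$, so sewing with $\eta^0$ is the identity.

For $\Sigma$ of genus $k$, define $x_\Sigma\in F(\Sigma)$ by requiring that sewing $d$ into all incoming circles gives $\eta^k\circ d$, or $d'\circ\eta^k\circ d$ if there is no outgoing circle. Sewing $d$ into all incoming circles but one then gives $\eta^k$ or $d'\circ\eta^k$, respectively. It follows that $x_\Sigma\circ x_{\Sigma'}=x_{\Sigma\circ\Sigma'}$.

The elements $x_\Sigma$ form a parallel trivialization of $F$, so $E\cong\Det^{-\cc}$. Finally, write $x_\Sigma=y_g\otimes[g]$ and set $Z_g(\Sigma)=Z(y_g)$. The relation defining $\Det^{\cc}$ gives $y_{e^{2\sigma}g}=e^{\cc S_L(\sigma,g)}y_g$, which is the asserted Weyl covariance.
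\end{proof}

\end{document}
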